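\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\title{Handle slides and the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use surgery of disks to show that in each fixed genus, a Heegaard diagram of the three-sphere can be made standard with a number of handle slides which is polynomial in the number of its crossings. We deduce explicit bounds for the number of Andrews--Curtis moves which trivialize a thickenable presentation.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 1$. A \emph{cut system} consists of $g$ disjoint simple closed curves on $S$ with connected complement. A \emph{Heegaard diagram} is a pair $(\alpha,\beta)$ of transverse cut systems, and the points of $\alpha\cap\beta$ are its \emph{crossings}. The diagram determines a closed 3-manifold $V\cup_S W$, where $V,W$ are the handlebodies in which $\alpha,\beta$ bound disks. A \emph{handle slide} replaces a curve by a band sum with another curve of the same system. The diagram is \emph{standard} if $\alpha_i$ meets $\beta_i$ once and misses $\beta_j$ for $j\neq i$.

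By Waldhausen's theorem \cite{W68}, isotopies and handle slides turn every diagram of $S^3$ into a standard one. The theorem does not say how many slides are needed, nor how complicated the intermediate diagrams are. Volodin, Kuznetsov and Fomenko \cite{VKF74} conjectured that a diagram of $S^3$ can be simplified monotonically by wave moves. This would give a polynomial bound and a fast algorithm which recognizes $S^3$. Their conjecture is true in genus two \cite{HOT80}, but it is false in higher genus \cite{VK77,O79}. For $g\geq 3$ the only earlier bound we know of is the one obtained by exhaustive search.

The same problem arises for the Andrews--Curtis conjecture. Lackenby \cite{L26} deduces from Waldhausen's theorem a computable bound for the number of moves which trivialize a thickenable presentation without stabilization. He asks for a development of the theory of Heegaard splittings which leads to an explicit bound. Our goal is to solve both problems. We show

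\begin{theo}\label{slides}
For every $g$ there is a number $c(g)$ with the following property. A Heegaard diagram of $S^3$ of genus $g$ with $n\geq 2$ crossings can be made standard by isotopies and at most $n^{c(g)}$ handle slides, through diagrams with at most $n^{c(g)}$ crossings.

The same holds with $n^{c(g)}$ replaced by $2^{C^{g^3}n}$, for an absolute constant $C$.
\end{theo}

The second bound makes the dependence on the genus explicit. We do not know whether there is a bound which is polynomial in both $g$ and $n$. The proof of the first bound also yields

\begin{theo}\label{recognize}
For every $g$ there is an algorithm which decides whether a Heegaard diagram of genus $g$ defines $S^3$, in time polynomial in the number of crossings.
\end{theo}

An \emph{Andrews--Curtis move} on a presentation inverts a relator, multiplies it by another relator, or conjugates it by a generator or its inverse. Relators are viewed as elements of the free group. A presentation is \emph{thickenable} if its 2-complex embeds in a 3-manifold.

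\begin{theo}\label{ac}
A thickenable presentation of the trivial group with $g$ generators and $g$ relators of total length $\ell\geq 2$ can be transformed to $\langle x_1,\dots,x_g\mid x_1,\dots,x_g\rangle$ with at most
\[\min\{\ell^{c(g)},\,2^{C^{g^3}\ell}\}\]
Andrews--Curtis moves. Here $c(g)$ only depends on $g$, and $C$ is absolute.
\end{theo}

As $g\leq \ell$, the bound is at most $2^{2^{O(\ell^3)}}$. Without thickenability there is no elementary bound, even for a fixed number of generators \cite{Br15,Li17}.

One of our tools is simple surgery, as in Section 2 of Hamenst\"adt's article \cite{H11}, which builds on \cite{MM04}. There one performs surgery of disks at outer components and keeps track of the intersections with a fixed test curve. We use a filling graph as the test object. This gives a quantitative form of the weak reductions of Casson--Gordon \cite{CG87} and Scharlemann--Thompson \cite{ST94}. The curves for these reductions are found on a family of spheres, as in Rieck's proof of Waldhausen's theorem \cite{R07}, which follows \cite{RS96}. The spheres come from the work of Rubinstein and Thompson \cite{T94}. For a triangulation with $t$ tetrahedra, King \cite{K01} bounded their complexity by $2^{O(t^2)}$. We need the bound $2^{O(t)}$, in a form in which a $k$-fold Dehn twist contributes only $O(\log k)$ to the exponent.

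\bigskip\noindent
{\bf Organization:} Section \ref{surgery} contains the surgery arguments. In Section \ref{level} we find a standard diagram of controlled size, given a family of spheres which meets the test graph in few points. Such families are constructed in Section \ref{width}, which can be read on its own. The three theorems are proved in Section \ref{proofs}.

\section{Surgery and weight}\label{surgery}

In this section $S^3=V\cup_S W$ is a Heegaard splitting of genus $g\geq 1$. We fix a graph $\tau\subset S$ which \emph{fills}, i.e.\ whose complementary components (the \emph{faces}) are open disks. Let $K\geq 2$ be an upper bound for its number of edges, so that $g\leq K$. We call a quantity \emph{polynomially bounded} if it is at most $K^C$. Throughout the paper, $C$ denotes an absolute constant whose value may change from one occurrence to the next.

The \emph{weight} of a collection of curves or arcs transverse to $\tau$ is the number of its intersection points with $\tau$. We use two observations without further mention. First, by straightening inside the faces we can arrange that two arcs in a face cross at most once. This keeps disjoint curves disjoint, and it bounds the number of intersections of two curves by the product of their weights. Second, $\tau$ and a collection of curves of polynomially bounded weight cut $S$ into a polynomially bounded number of cells. Thus connecting arcs in the complement of some of the curves can be chosen with a polynomially bounded number of intersections with $\tau$ and with the other curves. Several such arcs can be kept disjoint by running them along a spanning tree of the dual graph.

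A \emph{meridian} of $V$ is an essential simple closed curve on $S$ which bounds a disk in $V$. A \emph{system} of $V$ is a finite set of disjoint meridians. For a multicurve $A$ let $S_A$ be the surface obtained by cutting $S$ along $A$ and capping off with disks, called \emph{scars}. As in \cite{CG87,BV17} put
\[\hgt(A)=2g-1-\sum_F\max\{2\,{\rm genus}(F)-1,0\},\]
where $F$ runs through the components of $S_A$. Adding a disjoint curve to $A$ increases this \emph{height} if the curve is essential on $S_A$, and it preserves the height otherwise. A system is \emph{complete} if its height is $2g-1$.

We recall simple surgery from \cite{H11}. Let $D\subset V$ be a disk which meets a family of disjoint disks in a non-empty union of arcs. An outermost arc cuts off from $D$ an \emph{outer component} $D'$. This arc divides one disk of the family into two halves. Attaching to each half a parallel copy of $D'$ gives two disks which can be made disjoint from each other and from the family. The old boundary curve is a band sum of the two new ones.

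\begin{lemma}\label{surger}
Let $A$ be a system and $d$ a meridian of $V$, both of weight at most $K$. Then each $a\in A$ can be replaced by a set $a'$ of meridians in an arbitrarily small neighborhood of $a\cup d$ so that the following holds.
\begin{enumerate}
\item The union of the sets $a'$ is a system of polynomially bounded weight which is disjoint from $d$. If $a\cap d=\emptyset$ then $a'=\{a\}$.
\item For every $A_0\subset A$ we have $\hgt(\bigcup_{a\in A_0}a')\geq \hgt(A_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose disks bounded by $A$ and by $d$ which meet only in arcs. Perform simple surgeries at outer components of the disk bounded by $d$, and keep both new disks each time. A step reduces the number of intersections with $d$ and adds at most $2K$ to the weight. Thus there are at most $K^2$ steps. A surgered curve is inessential after compression along its two successors, so heights do not decrease. At the end, discard the curves which are inessential on $S$.
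\end{proof}

\begin{lemma}\label{slidelemma}
Two cut systems of meridians of $V$ of weight at most $K$ are related by a polynomially bounded number of handle slides. All curves and all sliding arcs which occur can be chosen of polynomially bounded weight.
\end{lemma}
\begin{proof}
Surger the first system at an outer component of the second. In $H_1(S;\mathbb Z/2)$ the old curve is the sum of the two new ones. Hence one of them forms a cut system with the remaining curves, and we keep only this one. After at most $K^2$ steps, each adding at most $K$ to the weight, the two systems are disjoint. Both are bases of the kernel of $H_1(S;\mathbb Z/2)\to H_1(V;\mathbb Z/2)$, so at most $g$ exchanges of single curves lead from one to the other.

Each of these steps replaces a curve $a$ by a curve $a^*$ disjoint from the current system. Cutting along this system gives a sphere with $2g$ holes in which $a^*$ separates the two copies of $a$. Join one copy of $a$ by disjoint arcs to the other holes on its side of $a^*$. The at most $2g$ slides along these arcs turn $a$ into $a^*$.
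\end{proof}

We now record how far the handles of the splitting can be reordered.

\begin{definition}
An \emph{ordered diagram} consists of complete systems $\alpha$ of $V$ and $\beta$ of $W$ and a linear order on their disjoint union, such that $b\in\beta$ is disjoint from $a\in\alpha$ whenever $b$ precedes $a$.
\end{definition}

A \emph{position} $p$ is a gap in the order, possibly at one of its ends. Let $A_p$ be the set of curves of $\alpha$ after $p$, and let $B_p$ be the set of curves of $\beta$ before $p$. These systems are disjoint. Write $\Sigma_p=S_{A_p\cup B_p}$, and let $Z_p\subset S$ be the complement of the scars in $\Sigma_p$. The \emph{area} of the diagram is the number of pairs $(i,j)$ of non-negative integers with
\[i\leq \hgt(A_p)\quad\text{and}\quad j\leq \hgt(B_p)\quad\text{for some }p.\]
The area is at most $4g^2$.

The diagram is \emph{reduced} if passing any curve changes one of the two heights. Deleting the curves which do not have this property produces a reduced diagram of the same area. The diagram is \emph{mixed} if for some $p$, a planar component of $Z_p$ is adjacent to both $A_p$ and $B_p$.

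\begin{lemma}\label{mixed}
If there is a mixed ordered diagram of weight at most $K$, then $V$ and $W$ have a common meridian of polynomially bounded weight.
\end{lemma}
\begin{proof}
In the planar component, join one boundary circle coming from $A_p$ by disjoint arcs to all the others coming from $A_p$. The frontier of a neighborhood of these circles and arcs is a curve which separates them from the circles coming from $B_p$. It therefore bounds disks in $V$ and in $W$. It is essential since there are essential curves on both of its sides.
\end{proof}

If the diagram is not mixed, then it begins with a curve of $\alpha$ and ends with a curve of $\beta$. It thus decomposes into \emph{blocks}, each consisting of a maximal run $I\subset\alpha$ followed by a maximal run $J\subset\beta$. The position $p$ between $I$ and $J$ is the \emph{top} of the block. The curves of $I\cup J$ lie in $Z_p$. Let $V_I$ and $W_J$ be obtained from $\Sigma_p\times[0,1]$ by attaching 2-handles along $I\times\{1\}$ and $J\times\{1\}$, respectively. In both manifolds we identify $\Sigma_p$ with $\Sigma_p\times\{0\}$. The remaining boundary components are incompressible. A \emph{weak reduction} of the block is a pair of disjoint curves $c,e\subset Z_p$ which are essential on $\Sigma_p$ and bound disks in $V_I$ and $W_J$, respectively.

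\begin{proposition}\label{increase}
Consider an ordered diagram of weight at most $K$ which is not mixed. If one of its blocks has a weak reduction of weight at most $K$, then there is an ordered diagram of larger area and of polynomially bounded weight.
\end{proposition}
\begin{proof}
Let $p$ be the top of the block, and omit $p$ from the notation. The curves $c,e$ need not be meridians, since an isotopy on $\Sigma$ may cross scars. We first correct this.

Surger the disk in $V_I$ bounded by $c$ at outer components of the disks bounded by $I$, keeping both disks each time. This shows that $c$ is obtained by band sums from a multicurve $c^*$ disjoint from $I$. The multicurve and the bands lie in a small neighborhood of $c\cup I$. Cutting $V_I$ along the disks of $I$ gives $\Sigma^-\times[0,1]$, where $\Sigma^-=S_{A\cup I\cup B}$. Hence each component of $c^*$ bounds a disk in $\Sigma^-$.

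Let $F$ be a component of $\Sigma^-$ which contains scars of $B$. If $F$ is a sphere then it has no other scars, because the diagram is not mixed. In this case $F$ is a component of $\Sigma$, and it misses $c\cup e\cup c^*$. Otherwise the disks in $F$ bounded by $c^*$ do not cover $F$. Join the scars of $B$ in $F$ by disjoint arcs in $Z-I$ to points outside these disks and outside the neighborhood of $c\cup I$. Let $\psi$ be the homeomorphism of $\Sigma$ which shrinks the scars and pushes them along the arcs, for all such $F$. It fixes $I$ and the scars of $A$.

The disks bounded by $\psi^{-1}(c^*)$ only contain scars of $A\cup I$. Therefore each component of $\psi^{-1}(c^*)$ is null-homotopic in $V$, and so is the curve $\psi^{-1}(c)\subset Z$. By Dehn's lemma it is a meridian of $V$. The multicurve $\psi^{-1}(c\cup e)$ arises from $c\cup e$ by adding one finger along an arc for each intersection with that arc. Its weight is thus polynomially bounded.

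Repeat this construction with the roles of $V,W$ exchanged. This time we push scars of $A$. The first curve changes only by slides over curves of $A$, so it remains a meridian of $V$. We obtain disjoint meridians $d$ of $V$ and $d'$ of $W$ in $Z$ which are essential on $\Sigma$ and have polynomially bounded weight. In particular
\begin{equation}\label{heights}
\hgt(A\cup d)>\hgt(A),\qquad \hgt(B\cup d')>\hgt(B).
\end{equation}

Apply Lemma \ref{surger} to $(\alpha,d)$ and to $(\beta,d')$. Put the successors of each curve in its place in the order, and insert first $d'$ and then $d$ at the position $p$. The curves of $A\cup B$ are unchanged. If $a\in\alpha$ is changed, then any $b\in\beta$ which precedes $a$ belongs to $B$. It is disjoint from $a\cup d$ and hence from the successors of $a$. Together with the symmetric statement for $\beta$, this shows that we obtain an ordered diagram.

By Lemma \ref{surger}(2), every pair counted in the old area is counted in the new one. The position between $d'$ and $d$ contributes the pair $(\hgt(A\cup d),\hgt(B\cup d'))$. By (\ref{heights}) this pair is new, since every old position $q$ satisfies $B_q\subset B$ or $A_q\subset A$.
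\end{proof}

\section{Weak reductions from level spheres}\label{level}

In this section we find weak reductions of polynomially bounded weight. A Morse function $h:S^3\to\mathbb R$ is called \emph{spherical} if all components of its regular level sets are spheres. Fix such a function.

\begin{definition}
A graph in $S^3$ is \emph{$K$-thin} if it has at most $K$ edges, and if each edge is a smooth arc which meets every level set of $h$ in at most $K$ points. We also require that the restriction of $h$ to each edge is a Morse function with distinct critical values.
\end{definition}

An arc which is sufficiently $C^2$-close to an edge of a $K$-thin graph meets every level in at most $K+4$ points. We may therefore perturb $S$ and $\tau$ so that $h\vert S$ is a Morse function.

\begin{lemma}\label{draw}
Let $\tau$ be $K$-thin, and consider essential curves on $S$ of total weight at most $K$. They can be isotoped, preserving their weights and keeping disjoint curves disjoint, so that their union with $\tau$ is $K^C$-thin.
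\end{lemma}
\begin{proof}
Choose a base point on the boundary of each face. An arc in the face cuts off a boundary interval which avoids the base point. Redraw the arc along this interval, with arcs for longer intervals slightly farther from the boundary. Then two arcs cross at most once, and they cross only if their endpoints are linked.

Each new arc is made up of $O(K)$ pieces. A piece either is $C^2$-close to a subarc of an edge, or it is a short turn. Near a turn there are coordinates on $S$ in which $h$ is a polynomial of degree at most two. In these coordinates we draw the turn with a bounded number of segments and circular arcs in general position, so it meets each level a bounded number of times. Smoothing and a small perturbation complete the proof.
\end{proof}

\begin{lemma}\label{weak}
Let $g\geq 2$ and let $\tau$ be $K$-thin. If a reduced ordered diagram of weight at most $K$ is not mixed, then one of its blocks has a weak reduction of polynomially bounded weight.
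\end{lemma}
\begin{proof}
Draw the diagram as in Lemma \ref{draw}. The order defines a handle decomposition of $S^3$ in which $\alpha$ consists of belt circles of 1-handles and $\beta$ of attaching circles of 2-handles. Its level surfaces are disjoint copies of the surfaces $\Sigma_p$. We choose them so that $Z_p$ is the complement of very thin annuli in a very close parallel copy of $S$. Let $\Theta$ be the union of the surfaces $\Sigma_p$ for the positions at the beginning or end of a block. It cuts $S^3$ into balls and the manifolds $V_I\cup W_J$ of the blocks. We may assume that $h\vert\Theta$ is Morse with distinct critical values.

\emph{Step 1: Choice of the block.} If there is only one block there is nothing to choose. Otherwise $A_p$ and $B_p$ are non-empty for a position $p$ between two blocks. Since $S$ is connected, a component of $Z_p$ is adjacent to both, and this component is not planar. So $\Theta$ has a component of positive genus, and some regular level sphere of $h$ meets $\Theta$ transversely in a family of curves not all of which are inessential on $\Theta$. Choose an essential one which is innermost on the sphere. It bounds a subdisk $E$ whose interior meets $\Theta$ only in inessential curves. We take the block whose manifold contains a collar of $\partial E$ in $E$. Disks with the same properties exist on all nearby levels.

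Let $p$ be the top of the chosen block. Write $\Sigma=\Sigma_p$, $Z=Z_p$ and $Y=V_I\cup_\Sigma W_J$. Let $a$ be the last curve of $I$ and $b$ the first curve of $J$. As the diagram is reduced, $a$ is essential on $S_{A_p}$. If $a$ bounded a disk in $\Sigma$, this disk would thus contain a scar of $B_p$, and the diagram would be mixed at the position before $a$. Hence $a$ is essential on $\Sigma$, and so is $b$.

\emph{Step 2: An isotopy which fixes a filling graph.} Let $N\subset Z$ be a thin annulus about $a$, and let $x$ be one of the arcs of $\tau$ which cross $N$. Define
\[G_a=\bigl((\tau\cap Z)-{\rm int}(N)\bigr)\cup\partial Z\cup\partial N\cup x.\]
This graph fills $\Sigma$, it is $K^C$-thin, and it meets $a$ in a single point.

Move $a$ within $N$ so that it crosses $x$ at a regular point of $h\vert x$, along a short arc $a_0$ on which $h$ is constant. There is a disk $D\subset V_I$ bounded by $a$ which contains a small disk $D_0$ lying in a level set of $h$, with $D_0\cap \Sigma=a_0$. The closure of $D-D_0$ is a disk which meets $\Sigma$ in an arc disjoint from $G_a$. Push $\Sigma$ across a thin neighborhood of this disk. This isotopy takes place in the interior of $Y$, and it fixes $G_a$ pointwise. At its end the surface meets the level set transversely along $\partial D_0$, and this curve is isotopic on the surface to the image of $a$. We need no information on how $D$ meets the levels of $h$.

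Define $G_b$ and a second isotopy in the same way. We obtain a family of surfaces $\Sigma^s\subset Y$, $s\in[-1,1]$, with $\Sigma^0=\Sigma$. For $s\leq 0$ it is the first isotopy, and for $s\geq 0$ it is the second. We carry the decomposition $Y=V_I\cup W_J$ along.

A \emph{level curve} of $\Sigma^s$ is a circle component of a level set of $h\vert\Sigma^s$ which contains no critical point. Let $U_V$ (or $U_W$) be the set of all $s$ for which some level curve is essential on $\Sigma^s$ and bounds a disk in $V_I$ (or in $W_J$). These sets are open, and $-1\in U_V$, $1\in U_W$.

\emph{Step 3: The sets $U_V,U_W$ cover $[-1,1]$.} Suppose first that there are several blocks. Given $s$, choose the level of $E$ so that $E$ is transverse to $\Sigma^s$. Among the curves of $E\cap(\Theta\cup\Sigma^s)$ which are essential on $\Theta\cup\Sigma^s$, take one which is innermost on $E$. Disk exchanges remove the inessential curves inside it, so it bounds a compressing disk for $\Theta\cup\Sigma^s$. It is not $\partial E$, since $\partial Y$ is incompressible in $V_I$ and in $W_J$. Hence it lies on $\Sigma^s$, and $s\in U_V\cup U_W$.

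If there is only one block then $\Sigma=S$, and we argue as in \cite{R07}. Perturb the family so that $h\vert\Sigma^s$ is a generic path of functions. The graphs move by a $C^2$-small amount and stay $K^C$-thin. Now a level contains at most two nondegenerate critical points or a single birth-death point. Suppose that all level curves of some $\Sigma^s$ bound disks on $\Sigma^s$. Then some singular level component has a regular neighborhood whose complement consists of disks. Either this neighborhood is a disk, or it has Euler characteristic at least $-2$ and at least two boundary circles. In both cases $\chi(S)\geq 0$, which is impossible. Thus there is an essential level curve. An innermost essential curve on a regular level sphere shows as before that $s\in U_V\cup U_W$.

\emph{Step 4: The estimate.} By connectedness there is some $s\in U_V\cap U_W$, say with $s\leq 0$. The two level curves are disjoint or equal, and in the second case we replace one of them by a nearby level curve. We may assume that they are transverse to $G_a$. They meet this thin graph in a polynomially bounded number of points. Carry them back to $\Sigma$ with the isotopy. In each face of $G_a$, move their arcs disjointly into a collar of the boundary of the face, and push the arcs which lie in scars out of the scars. The resulting curves lie in $Z$ and run along the edges of $G_a$ a polynomially bounded number of times. They form the required weak reduction.
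\end{proof}

We can now show

\begin{proposition}\label{standard}
Assume that $\tau$ is $K$-thin and that $V,W$ have complete systems of weight at most $K$. Then the splitting has a standard diagram of weight at most $K^{C^{g^3}}$.
\end{proposition}
\begin{proof}
Let $g=1$. Take one meridian of each handlebody. If they bound a bigon, replace the heavier side of an innermost bigon by a parallel copy of the lighter side. This reduces the number of intersections and does not increase the weight. When no bigon is left, the curves meet once because $H_1(S^3)=0$.

Let $g\geq 2$. Begin with the ordered diagram in which all curves of $\alpha$ precede all curves of $\beta$. Make it reduced and, unless it is mixed, apply Lemma \ref{weak} and Proposition \ref{increase}. Repeat this. Each round increases the area and raises the bound for the weight to an absolute power. Thus we reach a mixed diagram after at most $4g^2$ rounds. Lemma \ref{mixed} gives a common meridian $c$ of weight at most $K_1=K^{C^{g^2}}$.

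By Lemma \ref{surger} there are complete systems of $V,W$ which are disjoint from $c$ and have weight at most $K_1^C$. Draw these systems and $c$ as in Lemma \ref{draw}. The two disks bounded by $c$ form a sphere, which cuts $S^3$ into two balls. Let $S_1,S_2$ be the two sides of $c$ in $S$, each capped off with the disk in $V$. They are Heegaard surfaces of $S^3$ of smaller positive genus. The curves of the two systems which are essential on $S_i$ form complete systems for it. The part of $\tau\cup c$ in $S_i$ fills $S_i$ and is $K_1^C$-thin.

By induction each $S_i$ has a standard diagram of controlled weight. Pushing its arcs out of the capping disk multiplies the weight by at most $K_1^C$. The curves then lie in $S-c$ and are meridians of $V,W$, and together they form a standard diagram on $S$. Each of the at most $g$ stages of the induction multiplies the exponent of $K$ by at most $C^{g^2}$.
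\end{proof}

\section{Spherical functions for triangulations}\label{width}

The goal of this section is to construct spherical functions for which the 1-skeleton of a given triangulation is thin. Triangulations are obtained by gluing tetrahedra along faces and need not be simplicial. We refer to \cite{JR03} for normal surfaces. A surface is \emph{octagonal} if it is normal except for precisely one octagon. Two disjoint normal surfaces are \emph{parallel} if they are normally isotopic.

For $k\geq 2$ let $L(k)=\Delta_2\cup\dots\cup\Delta_k$ be the layered solid torus whose boundary edges meet the meridian $1,k,k+1$ times \cite{JS03}. Here $\Delta_2=L(2)$ is the solid torus with one tetrahedron. The torus $T_j=\partial L(j)$ has one vertex and three edges $c,e_j,e_{j+1}$. The edge $e_j$ meets the meridian $j$ times, and $e_{j+1}=e_j+c$ in homology. For $j\geq 3$ the tetrahedron $\Delta_j$ is attached to both triangles of $T_{j-1}$. Its pairs of opposite edges are $(e_{j-1},e_{j+1})$, $(e_j,e_j)$ and $(c,c)$.

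\begin{theorem}\label{sweep}
Let $\mathcal T$ be a triangulation of $S^3$ which consists of disjoint embedded solid tori $L(k_1),\dots,L(k_r)$ and $t$ further tetrahedra. Put $N=2^t\prod_i 16k_i$. Then there is a spherical function for which the 1-skeleton of $\mathcal T$ is $N^C$-thin.
\end{theorem}

The case $r=0$ is allowed. We begin by describing spheres in the solid tori (compare \cite{JS03}).

\begin{lemma}\label{layered}
Let $P$ be a normal or octagonal sphere and let $L$ be one of the tori $L(k_i)$.
\begin{enumerate}
\item The set of all $j$ for which $\Delta_j\subset L$ contains quadrilaterals of $P$ is a disjoint union of at most $C$ intervals. On each interval the number of quadrilaterals is an affine function of $j$.
\item If $P$ is normal and has a quadrilateral in $L$, then it has quadrilaterals in all but at most three tetrahedra of $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
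If $P\cap T_j$ contains essential curves, then one which is innermost on $P$ bounds a compressing disk for $T_j$. As the ambient manifold is $S^3$, these curves have intersection number at most one with the meridian.

Write $w(e)=\vert P\cap e\vert$. Suppose that for some $j\geq 3$ the tetrahedron $\Delta_j$ contains $m>0$ quadrilaterals disjoint from $e_{j-1}$ and $e_{j+1}$. Counting intersections with pairs of opposite edges gives
\[w(c)=w(e_j),\qquad w(e_{j-1})+w(e_{j+1})=2w(c)-2m.\]
So for $e=e_{j-1}$ or $e=e_{j+1}$ we have $w(e)<w(c)=w(e_j)$. On the torus with edges $c,e_j,e$ this forces a curve of slope $e$. But $e$ meets the meridian at least twice, a contradiction.

Hence if $j\geq 3$ and $\Delta_j$ does not contain the octagon, then $P\cap\Delta_j$ is the trace of an isotopy from $P\cap T_{j-1}$ to $P\cap T_j$, and it contains $\vert w(e_j)-w(c)\vert$ quadrilaterals. On a one-vertex torus, an inessential normal curve meets each edge twice, and an essential one meets each edge minimally. Therefore on a range of such indices there are integers $u,v$ with
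\[w(e_j)-w(c)=\vert uj+v\vert-\vert u\vert .\]
There are at most two ranges, and (1) follows. In (2), not all edges of $L$ have the same weight, so $(u,v)\neq(0,0)$. Then the above expression vanishes for at most two values of $j$.
\end{proof}

A \emph{sphere system} $F$ is a union of disjoint, pairwise non-parallel normal spheres which includes all vertex links. A \emph{region} is the closure of a component of $S^3-F$ which contains no vertex. In each triangle of $\mathcal T$, the regions cut out rectangles and one \emph{hexagon}. We call the three sides of a hexagon which lie in $F$ its \emph{corners}. In each tetrahedron the regions cut out blocks between parallel normal disks and, in addition, either one truncated tetrahedron or two \emph{prisms}. Prisms occur if the tetrahedron contains quadrilaterals, and each prism has two hexagons in its boundary.

Every region meets a hexagon, since the spheres are not parallel. By the proof of Lemma \ref{layered}, each hexagon in a torus $T_{j-1}$ is joined by a prism or a truncated tetrahedron to a hexagon in $T_j$. So every region meets one of at most $4t+3r$ hexagons. There are at most $4t+r$ vertices, and consequently
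\begin{equation}\label{kneser}
F\text{ has at most }8(t+r)\text{ components.}
\end{equation}

Let $m(F)-1$ be the largest number of points in which $F$ meets an edge; we use the same notation for other surfaces. Call $L(k_i)$ \emph{intact} if it contains no quadrilateral of $F$. Let $t(F)$ be the number of tetrahedra outside the intact tori which contain no quadrilateral of $F$, and define
\[N(F)=2^{t(F)}\prod_{L(k_i)\text{ intact}}16k_i .\]
By Lemma \ref{layered}(2) this number does not increase when a sphere is added. The next lemma charges the growth of $m$ to the decrease of $N$.

\begin{lemma}\label{small}
Let $F$ be a sphere system.
\begin{enumerate}
\item If $F$ is not maximal, then it extends by one sphere to a system $F'$ with
\[m(F')\leq 3\,m(F)\,\bigl(N(F)/N(F')\bigr)^C.\]
\item If $F$ is maximal, then every region with connected boundary contains an octagonal sphere $P$ with $m(P)\leq m(F)N(F)^C$.
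\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be a region. The union of its blocks between parallel disks with small neighborhoods of its rectangles and edge segments is an $I$-bundle whose horizontal boundary lies in $\partial Y$. Each component of the bundle has non-empty vertical boundary, and each vertical boundary annulus meets a hexagon.

\emph{Step 1: The $I$-bundle.} Suppose that some component of the bundle has at least two vertical boundary annuli. Let $R$ be one of them, with boundary circles $x,y$. As $Y$ is simply connected, $R$ separates $Y$. There are disjoint disks $D_x,D_y\subset\partial Y$ bounded by $x,y$ which lie on the same side of $R$. This is clear if $x,y$ lie on different spheres, and otherwise the two disjoint disks which they bound have this property.

Let $F_x$ be the sphere which contains $x$. Push $F_x-D_x$ slightly into $Y$, push a copy of $D_y$ a little farther, and join them by a horizontal annulus in the bundle near $R$. The result is a normal sphere $P\subset Y$ with $m(F\cup P)\leq 3m(F)$. Both $D_x$ and $F_x-D_x$ meet corners of hexagons outside the bundle: on one side of $x$ next to $R$, and on the other side next to the second vertical annulus. Thus $P$ has arcs parallel to some, but not to all, of the corners in $F_x$. So $P$ is not parallel to a sphere of $F$, and (1) holds.

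We may therefore assume that each component of the bundle has a single vertical annulus. This is automatic in (2). Since $S^3$ contains no projective plane, each component is then a product over a disk.

\emph{Step 2: Quadrilateral coordinates.} We use the crushing construction of Jaco and Rubinstein \cite[Section 4]{JR03}. If $Y$ contains no truncated tetrahedron, then every connected normal surface in $Y$ is parallel to the boundary. Otherwise glue the truncated tetrahedra of $Y$ along the chains of prisms which connect their hexagons, and cone off the boundary. This gives a triangulation $\mathcal T_Y$ of $Y$ with its boundary spheres coned off. The edges of $\mathcal T_Y$ correspond to the components of the bundle.

A normal or octagonal surface in $\mathcal T_Y$ gives a homeomorphic surface in $Y$: extend its arcs through the prisms, and replace its points on the edges by horizontal disks. This is a bijection onto the normal and octagonal surfaces in $Y$, and it takes vertex links to the spheres parallel to $\partial Y$. It multiplies the largest number of intersections with an edge by at most $m(F)$.

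Fix at most one type of quadrilateral or octagon in each tetrahedron of $\mathcal T_Y$. We use the following facts \cite{To98,Bu10}. A vector of non-negative multiplicities for these types comes from a surface if and only if it satisfies one homogeneous linear equation for each edge. In the integer matrix of these equations, each column has $\ell^1$-norm at most $C$. The surface is unique up to vertex links. If it has no vertex linking component, then it meets each edge in at most $C$ times the sum of the multiplicities. Indeed, the numbers of triangles then form a function on each vertex link which vanishes somewhere and whose jumps are given by the multiplicities.

Let $P\subset Y$ be a normal or octagonal sphere which is not parallel to $\partial Y$. Its \emph{support} is the set of tetrahedra of $\mathcal T_Y$ in which it has a quadrilateral or an octagon. The support is not empty. Let $q$ be the number of its tetrahedra outside the intact tori, and put
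\[M(P)=2^q\prod 2k_i\geq 2,\]
where the product is over the intact tori which meet the support.

On each interval from Lemma \ref{layered}(1) in such a torus, the multiplicities of $P$ have the form $y+z\vert j-j_0\vert$. Here $j_0$ is an endpoint of the interval and $y,z\geq 0$ are integers. We restrict attention to vectors with the same types as $P$ which have this form on the same intervals, and we use $y,z$ as variables. This leaves at most $q+1$ columns of norm at most $C$ and, for each torus in the product, at most $C$ columns of norm at most $Ck_i^2$.

For an integer matrix with $d$ columns of norms at most $\nu_1,\dots,\nu_d\geq 1$, every non-negative integer vector in the kernel is a sum of such vectors with entries at most $d\prod\nu_i$. This follows from Cramer's rule, Hadamard's inequality and Carath\'eodory's theorem, as in \cite{HLP99}. Hence in $\mathcal T_Y$ there is a Haken sum
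\begin{equation}\label{sum}
P+(\text{vertex links})=P_1+\dots+P_s,
\end{equation}
where no $P_i$ has a vertex linking component, the support of each $P_i$ is contained in that of $P$, and each $P_i$ meets every edge of $\mathcal T_Y$ at most $M(P)^C$ times.

\emph{Step 3: Conclusion.} For (1), choose a region $Y$ which contains a normal sphere not parallel to its boundary, and choose such a sphere $P$ with minimal support. The left side of (\ref{sum}) has positive Euler characteristic, so some $P_i$ has a sphere component $P'$. It is not parallel to $\partial Y$, and by minimality it has the same support as $P$. Put $F'=F\cup P'$. Lemma \ref{layered}(2) gives $N(F)/N(F')\geq M(P)$, and (1) follows.

In (2) the region $Y$ is a ball in which every normal sphere is parallel to the boundary. By the theorem of Rubinstein and Thompson, such a region contains an octagonal sphere $P$ (\cite{T94}, see also \cite[Section 5]{JR03}). Precisely one component of one summand in (\ref{sum}) contains an octagon. All other components are normal and not vertex links, so by maximality of $F$ they have non-positive Euler characteristic. The octagonal component is therefore a sphere. As $M(P)\leq N(F)$, it satisfies the required bound.
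\end{proof}

\begin{proof}[Proof of Theorem \ref{sweep}]
The system $F_0$ of vertex links has $m(F_0)=3$ and $N(F_0)=N$. Extend it to a maximal system $F$ with Lemma \ref{small}(1). The quotients in that lemma telescope, so (\ref{kneser}) yields
\[m(F)\leq 3^{1+8(t+r)}N^C\leq N^{C'}\]
for an absolute constant $C'$. Note also that $\mathcal T$ has at most $6N$ edges.

In each region $Y$ we choose a sphere $P_Y$. If $\partial Y$ is connected, take the octagonal sphere from Lemma \ref{small}(2), and call both of its sides \emph{free}. If not, then since $Y$ is connected, some edge segment in $Y$ joins two different boundary spheres. Let $P_Y$ be the frontier of a neighborhood of these spheres and the segment, and call the side facing away from them free. In both cases $P_Y$ meets the 1-skeleton at most $N^C$ times.

Now apply normalization in the presence of a barrier (\cite{T94}, \cite[Section 3]{JR03}). It moves $P_Y$ monotonically into a free side, within $Y$, until it is a normal surface, possibly empty. The moves are isotopies, compressions, and deletions of spheres inside tetrahedra. They never increase the number of intersections with the 1-skeleton. All intermediate surfaces are unions of spheres, and by maximality the final spheres are parallel to components of $\partial Y$.

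Cutting $Y$ along the final spheres leaves precisely one component which is not a product between parallel normal spheres. Consider the component swept out by the moves, including the initial neighborhood in the second case. It contains an octagon or two different components of $\partial Y$, so it is not such a product. Thus all other components are products, and we sweep them out by parallel normal spheres. The balls about the vertices are swept out by vertex links.

We have cut $S^3$ along spheres into at most $N^C$ pieces. Each piece carries a Morse function which is constant and regular on each boundary sphere. Its regular levels are unions of spheres, and its levels meet the 1-skeleton at most $N^C$ times. The dual graph of this decomposition is a tree. Hence after changing signs and adding constants, the functions fit together to a spherical function. A level of this function meets the 1-skeleton in at most the sum of the bounds for the pieces. A small perturbation puts the edges in general position.
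\end{proof}

{\bf Remark:} Near a vertex, the levels of this function are concentric spheres and the edges are radial. A subcomplex of $\mathcal T$ which is a surface can therefore be smoothed, keeping its 1-skeleton $N^C$-thin.

\section{Handle slides and presentations}\label{proofs}

In this last section we prove the results from the introduction. The polynomial bound requires a triangulation of logarithmic size, up to layered solid tori. It is obtained from the following comparison of Dynnikov \cite{D22} between intersection numbers and the zipped word length.

\begin{proposition}\label{zipped}
Let $\tau_0$ be a triangulation of $S$ with a single vertex, viewed as a marked point. There are a finite set $\mathcal D$ of Dehn twists and a number $\kappa$ with the following property. Every mapping class $\phi$ of the marked surface is a product $\delta_1^{k_1}\cdots\delta_r^{k_r}$ with $\delta_i\in\mathcal D$, $k_i\neq 0$ and
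\[\sum_i\log(\vert k_i\vert+1)\leq\kappa\log\bigl(\iota(\tau_0,\phi\tau_0)+2\bigr).\]
\end{proposition}

Here $\iota$ is the total intersection number of the edges. From now on $c(g)$ denotes a number which only depends on $g$ and which may change from line to line.

\begin{lemma}\label{testgraph}
Let $(\alpha,\beta)$ be a diagram of $S^3$ of genus $g$ with $n\geq 2$ crossings. For $K=2^{Cn}$, and also for $K=n^{c(g)}$, there are a spherical function and a $K$-thin filling graph $\tau\subset S$ for which $\alpha,\beta$ have weight at most $K$.
\end{lemma}
\begin{proof}
Each curve of $\alpha$ meets $\beta$, so $g\leq n$. Adding $O(g)$ arcs to $\alpha\cup\beta$ gives a filling graph $G$ with $O(n)$ edges. Subdivide its faces and the disks bounded by $\alpha,\beta$ barycentrically, and cone off the two complementary balls. This is a triangulation with $O(n)$ tetrahedra. Let $\tau$ be the 1-skeleton of $S$, and push $\alpha,\beta$ into transverse position. Theorem \ref{sweep} with $r=0$ gives the first statement.

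For the second, fix a model handlebody of genus $g$ with a cut system $\alpha_0$ of meridians and a one-vertex triangulation $\tau_0$ of its boundary. Cut $S$ along $\alpha$, and join a base point to matching points on the $2g$ holes by disjoint arcs which meet $G$ at most $n^C$ times. These arcs determine an orientation preserving identification of the model surface with $S$ which takes $\alpha_0$ to $\alpha$, and which takes $\tau_0$ to a graph meeting $G$ at most $n^{c(g)}$ times. Do the same for $\beta$, with the same base point. Using the first identification we then have
\[\alpha=\alpha_0,\qquad\beta=\phi(\alpha_0),\qquad\iota(\tau_0,\phi\tau_0)\leq n^{c(g)}.\]
Let $\tau$ be the 1-skeleton of a fixed simplicial subdivision of $\tau_0$. The weights of $\alpha,\beta$ are at most $n^{c(g)}$.

Write $\phi$ as in Proposition \ref{zipped}. Then $r\leq c(g)\log n$ and $\prod\vert k_i\vert\leq n^{c(g)}$. The manifold of the diagram is obtained from two model handlebodies with $r$ copies of $S\times[0,1]$ between them by a Dehn surgery in each copy. The surgery for $\delta_i^{k_i}$ takes place on the twist curve in $S\times\{1/2\}$. Its slope is $\mu\pm k_i\lambda$, where $\mu$ is the meridian of the curve and $\lambda$ is its surface framing. The boundary of the first handlebody is the given Heegaard surface.

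Choose once and for all triangulations of the model handlebody and of the exteriors of the twist curves in $S\times[0,1]$. We require that they induce the fixed subdivision on each copy of $S$, and that they induce on each boundary torus the one-vertex triangulation with edges $\lambda,\mu,\mu\pm\lambda$, with one choice for each sign. For $\vert k_i\vert\geq 2$ and the appropriate sign, the surgery slope meets these edges $1,\vert k_i\vert,\vert k_i\vert+1$ times, so the filling is a copy of $L(\vert k_i\vert)$. For $\vert k_i\vert=1$ use a fixed triangulation of the filled piece. At most $c(g)\log n$ tetrahedra lie outside the layered solid tori. Thus Theorem \ref{sweep} applies with $N\leq n^{c(g)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slides}]
Let $\tau,K$ be as in Lemma \ref{testgraph}. By Proposition \ref{standard} there is a standard diagram $(\alpha^*,\beta^*)$ of the same splitting of weight at most $K_*=K^{C^{g^3}}$. Lemma \ref{slidelemma} transforms $\alpha$ to $\alpha^*$ and $\beta$ to $\beta^*$ with at most $K_*^C$ slides, through systems of weight at most $K_*^C$. The number of crossings of an intermediate diagram is at most the product of the weights. The two values of $K$ give the two bounds.
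\end{proof}

\begin{proof}[Proof of Theorem \ref{recognize}]
The graph $\tau$ in the second part of the proof of Lemma \ref{testgraph} can be constructed in polynomial time for any diagram of genus $g$. It is the 1-skeleton of a triangulation whose size only depends on $g$. If the diagram defines $S^3$, then the splitting has a standard diagram of weight at most $n^{c(g)}$. Its two systems can be made normal without increasing their weights.

A normal multicurve is determined by its intersection numbers with the edges, so there are polynomially many pairs to examine. For each pair we check that both multicurves are cut systems and that they become standard when bigons are removed. We also check that they consist of meridians of $V$ and $W$. This amounts to the free reduction of the words which record their crossings with $\alpha$ and $\beta$. All tests take polynomial time, and some pair passes them if and only if the diagram defines $S^3$.
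\end{proof}

\begin{proof}[Proof of Theorem \ref{ac}]
We pass to a Heegaard diagram as in \cite{L26}. The 2-complex of the presentation is contractible, so by the Poincar\'e conjecture, proved by Perelman, its regular neighborhood is a ball. This ball is obtained from a handlebody $V$ with $\pi_1(V)=\langle x_1,\dots,x_g\rangle$ by attaching 2-handles along curves $\beta_i$ which spell the relators. Let $\alpha$ be the cut system dual to the generators. Then $(\alpha,\beta)$ is a diagram of $S^3$ with $\ell$ crossings. Choose $K_*$ and $(\alpha^*,\beta^*)$ as in the proof of Theorem \ref{slides}.

We only perform the slides from $\beta$ to $\beta^*$. All curves and sliding arcs meet $\alpha$ at most $K_*^C$ times. Thus a slide replaces a relator $r_i$ by $r_iur_j^{\pm1}u^{-1}$, up to conjugation, where $u$ and the conjugating words have length at most $K_*^C$. So $K_*^C$ Andrews--Curtis moves lead to relators spelled by $\beta^*$.

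Join a base point to each $\beta_i^*$ by an arc of weight at most $K_*^C$ which is disjoint from $\alpha^*$. The resulting loops $y_1,\dots,y_g$ are dual to $\alpha^*$, and hence they form a basis of $\pi_1(V)$. Its total length $L$ is at most $K_*^C$, and at most $K_*^C$ conjugations by generators turn the relators into the $y_i$.

By Whitehead's theorem \cite[Section I.4]{LS77}, a tuple of words which is not of minimal length in its orbit under the automorphism group is shortened by a Whitehead automorphism. Therefore the automorphism $x_i\mapsto y_i$ is a product $\omega_1\cdots\omega_s$ of $s\leq L$ Whitehead automorphisms. The images of $(x_1,\dots,x_g)$ under $\omega_1\cdots\omega_j$ and under $\omega_1\cdots\omega_{j-1}$ differ by $O(g)$ inversions and multiplications of entries. Thus $O(gL)$ further moves lead to the standard presentation. Altogether we have used at most $K_*^C$ moves.
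\end{proof}

\begin{thebibliography}{VKF74}

\bibitem[BV17]{BV17} I.~Biringer, N.~Vlamis, \emph{Automorphisms of the compression body graph}, J. London Math. Soc. 95 (2017).

\bibitem[Br15]{Br15} M.~Bridson, \emph{The complexity of balanced presentations and the Andrews--Curtis conjecture}, arXiv:1504.04187.

\bibitem[Bu10]{Bu10} B.~Burton, \emph{Quadrilateral-octagon coordinates for almost normal surfaces}, Experiment. Math. 19 (2010).

\bibitem[CG87]{CG87} A.~Casson, C.~Gordon, \emph{Reducing Heegaard splittings}, Topology Appl. 27 (1987).

\bibitem[D22]{D22} I.~Dynnikov, \emph{Counting intersections of normal curves}, J. Algebra 607 (2022).

\bibitem[H11]{H11} U.~Hamenst\"adt, \emph{Asymptotic dimension and the disk graph I}, arXiv:1101.1843.

\bibitem[HLP99]{HLP99} J.~Hass, J.~Lagarias, N.~Pippenger, \emph{The computational complexity of knot and link problems}, J. ACM 46 (1999).

\bibitem[HOT80]{HOT80} T.~Homma, M.~Ochiai, M.~Takahashi, \emph{An algorithm for recognizing $S^3$ in 3-manifolds with Heegaard splittings of genus two}, Osaka J. Math. 17 (1980).

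\bibitem[JR03]{JR03} W.~Jaco, J.~H.~Rubinstein, \emph{0-efficient triangulations of 3-manifolds}, J. Differential Geom. 65 (2003).

\bibitem[JS03]{JS03} W.~Jaco, E.~Sedgwick, \emph{Decision problems in the space of Dehn fillings}, Topology 42 (2003).

\bibitem[K01]{K01} S.~King, \emph{The size of triangulations supporting a given link}, Geom. Topol. 5 (2001).

\bibitem[L26]{L26} M.~Lackenby, \emph{The stable Andrews--Curtis conjecture and thickenable presentations of the trivial group}, arXiv:2606.06122.

\bibitem[Li17]{Li17} B.~Lishak, \emph{Balanced finite presentations of the trivial group}, J. Topol. Anal. 9 (2017).

\bibitem[LS77]{LS77} R.~Lyndon, P.~Schupp, \emph{Combinatorial group theory}, Springer 1977.

\bibitem[MM04]{MM04} H.~Masur, Y.~Minsky, \emph{Quasiconvexity in the curve complex}, Contemp. Math. 355 (2004).

\bibitem[O79]{O79} M.~Ochiai, \emph{A counterexample to a conjecture of Whitehead and Volodin--Kuznetsov--Fomenko}, J. Math. Soc. Japan 31 (1979).

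\bibitem[R07]{R07} Y.~Rieck, \emph{A proof of Waldhausen's uniqueness of splittings of $S^3$ (after Rubinstein and Scharlemann)}, Geom. Topol. Monogr. 12 (2007).

\bibitem[RS96]{RS96} J.~H.~Rubinstein, M.~Scharlemann, \emph{Comparing Heegaard splittings of non-Haken 3-manifolds}, Topology 35 (1996).

\bibitem[ST94]{ST94} M.~Scharlemann, A.~Thompson, \emph{Thin position for 3-manifolds}, Contemp. Math. 164 (1994).

\bibitem[T94]{T94} A.~Thompson, \emph{Thin position and the recognition problem for $S^3$}, Math. Res. Lett. 1 (1994).

\bibitem[To98]{To98} J.~Tollefson, \emph{Normal surface $Q$-theory}, Pacific J. Math. 183 (1998).

\bibitem[VK77]{VK77} O.~Viro, V.~Kobel'skii, \emph{The Volodin--Kuznetsov--Fomenko conjecture on Heegaard diagrams is false}, Uspekhi Mat. Nauk 32 (1977).

\bibitem[VKF74]{VKF74} I.~Volodin, V.~Kuznetsov, A.~Fomenko, \emph{The problem of discriminating algorithmically the standard three-dimensional sphere}, Russian Math. Surveys 29 (1974).

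\bibitem[W68]{W68} F.~Waldhausen, \emph{Heegaard-Zerlegungen der 3-Sph\"are}, Topology 7 (1968).

\end{thebibliography}

\end{document}
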